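\documentclass[12pt,a4paper]{article}
\usepackage[small]{titlesec}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{rem}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dif}{\mathrm{d}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Thermodynamic Limit of Non-Hermitian and Lyapunov Spectra for Disordered Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random operators of finite range on $\Z^d$ which need not be self-adjoint, such as the Hatano--Nelson model. The potential is bounded and has a H\"older continuous distribution. We prove in every dimension that the eigenvalue distribution of large samples converges. The limit is the Brown measure for periodic boundary conditions, and is given by the amoeba formula for open samples of any shape. That formula is also proven for translation invariant operators with vanishing on-site noise. As a consequence of the first result, the Lyapunov exponents of the Anderson model on a strip have a limiting distribution as the width grows, which is expressed by a bulk index.
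\end{abstract}

\section{Introduction}

The density of states of a self-adjoint lattice Hamiltonian is a bulk property: It can be computed from any large sample, whatever its boundary conditions. This fails for non-Hermitian operators. The standard example is the model of Hatano and Nelson \cite{HN}, in which a particle in a random potential prefers one direction of hopping to the opposite one. Its eigenvalues are real on a segment, but may fill curves in the complex plane on a ring. Such sensitivity to the boundary is known as the \emph{skin effect}. Does the eigenvalue distribution have a limit at all in dimension $d\ge2$? If so, does it depend on the shape of the sample, and can it be read off the infinite system? A question of similar standing arises for the self-adjoint Anderson model. On a strip with $N$ channels it has $2N$ Lyapunov exponents. Do they have a limiting distribution as $N\to\infty$?

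We answer these questions by building on an idea of Graf and Shapiro \cite{GS}. They showed that the bulk index of a disordered chiral chain counts both its zero modes at an edge and its negative Lyapunov exponents. Now the singular values of a non-Hermitian operator $H-z$ are the energies of the chiral Hamiltonian
\begin{equation}\label{eq:chiral}
\begin{pmatrix}0&(H-z)^*\\ H-z&0\end{pmatrix}.
\end{equation}
Its edge modes give rise to exponentially small singular values, and these are the obstacle to computing $\det(H-z)$ from the bulk. On the other hand, the imaginary gauge transformation $H\mapsto e^{-gx}He^{gx}$ shifts all Lyapunov exponents by $-g$. This suggests two things. The index, as a function of $g$, should be the counting function of the Lyapunov spectrum. And edge modes should be removable by a choice of gauge, which leaves the determinant unchanged.

In higher dimension the small singular values are not known to sit at the boundary, so we let the gauge be an arbitrary function of the site. The main estimate says that in a suitable gauge their contribution to the determinant is negligible. A homogenization argument then replaces that gauge by a linear one. Neither localization nor a gap is assumed.

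Section~\ref{sec:results} contains the setting and the results. The main estimate is proven in Section~\ref{sec:gauge}. Section~\ref{sec:clean} deals with the translation invariant case, where homogenization reduces to convexity. The general case and the Lyapunov spectrum are treated in Section~\ref{sec:proof}. Some technical steps are left to the Appendix.

We end the introduction with an account of earlier work. For tridiagonal random matrices the limiting eigenvalue distribution was found by Goldsheid and Khoruzhenko \cite{GK1,GK2}, and for banded Toeplitz matrices it goes back to \cite{SS,Hi}. Wang, Song and Wang \cite{WSW} conjectured the extension of the latter result to $d\ge2$, the \emph{amoeba formula}, for samples of generic shape or with weak local disorder. The link between the skin effect and winding numbers is discussed in \cite{OKSS,CH}. Noise added to \emph{all} matrix entries is known to produce the Brown measure \cite{Br,Sn,BPZ}, but it thereby erases the skin effect. The large volume limit of Lyapunov spectra was raised by Ruelle \cite{Ru}; see also \cite{EW}. It is known for mean-field models \cite{Ne}, and the exponents of some multichannel models can be computed exactly \cite{Gr}. Sinai \cite{Si} studied particle systems with the limits of volume and time taken in reverse order. For the Anderson strip the Thouless formula \cite{CS} gives the mean of the positive exponents. The relation between determinants and Lyapunov exponents at fixed width is found in \cite{Mo,De}. We are not aware of a proof in $d\ge2$ of any of the three limit theorems below.

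As to methods, Lemma~\ref{lem:cap} is proven by Gurvits' capacity argument for stable polynomials \cite{Gu}, in a weighted form close to \cite{AO,SV}. The average over the potential is that of \cite{AM}, and Section~\ref{sec:proof} borrows from stochastic homogenization \cite{DM}. For dimers, whose determinants are sums of positive terms, similar variational formulas are known \cite{CKP,KOS}.

\section{The model and the results}\label{sec:results}

\subsection{Non-Hermitian lattice systems}

Let $\A\subset\Z^d\setminus\{0\}$ be a finite set of hopping vectors, and let $H$ act on $\ell^2(\Z^d)$ by
\begin{equation}\label{eq:H}
(H\psi)(x)=\sum_{a\in\A}t_a(x)\psi(x+a)+V(x)\psi(x)\,.
\end{equation}
The \emph{coefficients} $t_a(x)$, $V(x)$ are complex random variables with joint law $\Pp$. We use the maximum norm on $\Z^d$ and set $\rho:=\max_{a\in\A}|a|$.

\begin{assumption}\label{a:erg}
$\Pp$ is stationary and ergodic under translations. For some $M\ge1$ we have $M^{-1}\le|t_a(x)|\le M$ and $|V(x)|\le M$.
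\end{assumption}

\begin{assumption}\label{a:reg}
There are $s\in(0,1]$ and $K<\infty$ such that the conditional distribution $\nu$ of $V(x)$, given all other coefficients, almost surely obeys
\[
\sup_{w\in\C}\int|v-w|^{-s}\,\dif\nu(v)\le K\,.
\]
\end{assumption}

\begin{rem}
Assumption~\ref{a:reg} holds if the $V(x)$ are i.i.d., independent of the hopping, and have a H\"older continuous law, for instance a bounded density on $\R$ or on $\C$. The disorder may be arbitrarily weak. Bernoulli potentials are not covered.
\end{rem}

\paragraph{Samples.}
We split $\{1,\dots,d\}$ into a set $I$ of periodic directions and a set $J$ of open ones, either of which may be empty. Thus $\R^d=\R^I\oplus\R^J$. A sample is a set
\[
\Lambda=\prod_{i\in I}(\Z/L_i\Z)\times\Omega\,,\qquad n:=|\Lambda|\,,
\]
with $\Omega\subset\Z^J$ finite and non-empty. The $n\times n$ matrix $H_\Lambda$ is given by \eqref{eq:H}. The coefficients are taken at the representatives $1\le x_i\le L_i$, the site $x+a$ is computed modulo the periods, and terms with $x+a\notin\Lambda$ are dropped.

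Let $\delta(x)$ be the distance from $x$ to the complement of $\Lambda$, with $\delta=\infty$ if $J=\emptyset$. The sample has \emph{size} at least $L$ if all $L_i\ge L$ and
\[
\#\{x\in\Lambda\mid\delta(x)\le b\}\le nb/L\,,\qquad(b\ge1)\,.
\]
This implies $n\ge L$. The limit $L\to\infty$ refers to any sequence of such samples with $I,J$ fixed. The sets $\Omega$ may thus form any van Hove sequence, and the aspect ratios are arbitrary.

\begin{assumption}\label{a:conn}
Every vector in $\Z^d$ is a sum of elements of $\A\cup-(\A\cap\R^I)$.
\end{assumption}

This is so for all $I$ if $\A$ generates $\Z^d$ as a semigroup, e.g.\ if it contains the nearest neighbors $\pm e_i$.

\paragraph{Bulk potential.}
A \emph{gauge} is a real function $u$ of the site. We write $H^u:=e^{-u}He^{u}$, which amounts to
\[
t_a(x)\mapsto t_a(x)e^{\nabla_au(x)}\,,\qquad\nabla_au(x):=u(x+a)-u(x)\,,
\]
and $\nabla u:=(\nabla_{e_i}u)_{i=1}^d$. A vector $g\in\R^d$ stands for the gauge $x\mapsto g\cdot x$.

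\begin{defn}
For $z\in\C$, $g\in\R^d$ and $r>0$ let
\[
R_r(z,g):=\tfrac12\,\E\big\langle\delta_0,\log\big((H^g-z)(H^g-z)^*+r^2\big)\delta_0\big\rangle\,,
\]
where $\delta_0$ is the unit vector at the origin. The Ronkin function and the bulk potential are
\[
R(z,g):=\lim_{r\downarrow0}R_r(z,g)\,,\qquad U_J(z):=\inf_{g\in\R^J}R(z,g)\,.
\]
\end{defn}

Thus $e^R$ is the Fuglede--Kadison determinant of $H^g-z$. We will see that $R$ is finite, and convex in $g$. Where $H^g-z$ is invertible, $\nabla_gR$ is its vector of winding numbers per unit cross-section, i.e.\ the bulk index of the corresponding Hamiltonian \eqref{eq:chiral}. We use that name for $\nabla_gR$ in general.

Let $\mu_\Lambda$ be the normalized counting measure of the eigenvalues of $H_\Lambda$, with algebraic multiplicity.

\begin{thm}[Variational formula]\label{thm:main}
Under Assumptions \ref{a:erg}--\ref{a:conn} we have, for every $z\in\C$,
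\begin{equation}\label{eq:main}
\lim_{L\to\infty}\frac1n\log|\det(H_\Lambda-z)|=U_J(z)\qquad\text{in }L^1(\Pp)\,.
\end{equation}
Moreover $\mu_\Lambda$ converges weakly, in probability, to the probability measure $\mu_J:=(2\pi)^{-1}\Delta U_J$.
\end{thm}

For tori ($J=\emptyset$) the limit is, by definition, the Brown measure of $H$. For open samples it does not depend on their shape. The skin effect is absent precisely if the index can be taken to vanish in the open directions:

\begin{cor}\label{cor:skin}
We have $\mu_J=\mu_\emptyset$ if and only if, for almost every $z$, the restriction of $R(z,\cdot)$ to $\R^J$ is minimal at $g=0$.
\end{cor}

\paragraph{Vanishing disorder.}
Let $H^0$ be the operator \eqref{eq:H} with constant $t_a\ne0$ and without potential. By Fourier transformation its Ronkin function is the classical one,
\begin{equation}\label{eq:ronkin}
R(z,g)=\int_{[0,2\pi]^d}\log\Big|\sum_{a\in\A}t_ae^{a\cdot(g+ik)}-z\Big|\,\frac{\dif k}{(2\pi)^d}\,.
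\end{equation}

\begin{thm}[Amoeba formula]\label{thm:clean}
Let $\A$ generate $\Z^d$ as a semigroup, and let $V$ be bounded and obey Assumption~\ref{a:reg}. Let $\eta=\eta_L>0$ satisfy
\[
\eta\to0\,,\qquad\log(1/\eta)=o(L^{1/3})\,.
\]
Then the conclusions of Theorem~\ref{thm:main} hold for $H_\Lambda=(H^0+\eta V)_\Lambda$, with $U_J$ computed from \eqref{eq:ronkin}.
\end{thm}

For $I=\emptyset$ this is the formula of \cite{WSW}. The noise may be as small as any inverse power of $L$. We make no claim about noise confined to the boundary, or about $\eta=0$.

\subsection{The Lyapunov spectrum of wide strips}

Let $d\ge2$ and $1\in I$. Suppose that $e_1\in\A$ and that $a_1\le0$ for all other $a\in\A$, and set $q:=\max\{-a_1\mid a\in\A\cup\{0\}\}$. Let $\Gamma$ be a sample of size at least $L$ in the directions $2,\dots,d$, and $N:=|\Gamma|$. On the strip $\Z\times\Gamma$ we view $\psi$ as a sequence of vectors $\psi_j\in\C^N$. The equation $((H-z)\psi)_j=0$ determines $\psi_{j+1}$ and takes the form
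\[
\Psi_{j+1}=T_j\Psi_j\,,\qquad\Psi_j:=(\psi_j,\dots,\psi_{j-q})\,.
\]
Let $\sigma_i(k)$, $i=1,\dots,(q+1)N$, be the singular values of $T(k):=T_k\cdots T_1$. If $\Pp$ is ergodic under the shift by $e_1$, the Lyapunov exponents
\[
\gamma_i:=\lim_{k\to\infty}k^{-1}\log\sigma_i(k)\in[-\infty,\infty)
\]
exist almost surely and are deterministic. For $h\in\R$ we set
\[
F_{k,\Gamma}(h):=\frac1N\,\E\sum_i\Big(\frac{\log\sigma_i(k)}k-h\Big)_+\,,\qquad f(h):=\inf_{g\in\R^J}R(z,he_1+g)\,.
\]

\begin{thm}[Lyapunov spectrum]\label{thm:lyap}
In this setting let Assumptions \ref{a:erg}--\ref{a:conn} hold, and let $\Pp$ be ergodic under the shift by $e_1$. Then for all $z\in\C$ and $h\in\R$
\begin{equation}\label{eq:lyap}
\lim_{L\to\infty}\frac1N\sum_i(\gamma_i-h)_+=f(h)-h-\E\log|t_{e_1}(0)|\,.
\end{equation}
Wherever the convex function $f$ is differentiable,
\begin{equation}\label{eq:count}
\lim_{L\to\infty}\frac1N\#\{i\mid\gamma_i>h\}=1-f'(h)\,.
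\end{equation}
If $f(h)=R(z,he_1)$, as is the case for periodic cross-sections, then $F_{k,\Gamma}(h)$ converges to \eqref{eq:lyap} however $k$ and $L$ tend to infinity.
\end{thm}

\begin{example}
The Anderson model has $\A=\{\pm e_i\}$, $t_a=1$ and real i.i.d.\ $V(x)$, so that $q=1$. By reflection symmetry $R$ is even in each $g_i$, and by convexity $f(h)=R(z,he_1)$. The exponents are bounded uniformly in $N$. Hence, at every energy $z$,
\[
\frac1{2N}\sum_{i=1}^{2N}\delta_{\gamma_i}\longrightarrow\frac12\,\partial_h^2R(z,he_1)
\]
weakly, with the same limit for open and for periodic cross-sections. The case $h=0$ of \eqref{eq:lyap} is the limit of the Thouless formula.
\end{example}

\begin{example}
For $d=2$ and $\A=\{e_1,\pm e_2\}$ we have $q=0$, and $T(k)$ is a product of random tridiagonal matrices. Eq.~\eqref{eq:count} says that the bulk index $f'(h)$ is the fraction of exponents below $h$. This is the index formula of \cite{GS} for infinitely many channels.
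\end{example}

\section{Gauging away the edge states}\label{sec:gauge}

From now on $z$ is fixed. We absorb it into the potential, enlarge $M$ accordingly, and drop it from the notation. Constants $C$ do not depend on the sample. For an $n\times n$ matrix $A$ and $r>0$ let
\[
\Phi_r(u):=\tfrac12\log\det\big(A^u(A^u)^*+r^2\big)\,,\qquad\varphi_r:=\inf_{u\in\R^n}\Phi_r(u)\,.
\]
Since $\det A^u=\det A$, we have $\log|\det A|\le\varphi_r$. The aim of this section is an approximate converse.

\begin{rem}
The derivative of $\Phi_r$ in $u(x)$ is the diagonal entry at $x$ of
\[
r^2\big(A^u(A^u)^*+r^2\big)^{-1}-r^2\big((A^u)^*A^u+r^2\big)^{-1}\,.
\]
This is the chirality carried at $x$ by the states of energy $\lesssim r$, a local version of the edge index of \cite{GS}. A minimizing gauge makes it vanish at every site.
\end{rem}

We denote by $A[D,S]$ the submatrix with rows $D$ and columns $S$, and set $A_S:=A[S,S]$. Empty determinants equal $1$.

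\begin{lem}\label{lem:cap}
For every complex $n\times n$ matrix $A$ and every $r>0$,
\begin{equation}\label{eq:cap}
e^{2\varphi_r}\le(1+r)^n\sum_{S\subset\{1,\dots,n\}}r^{|S|}\,|\det A_{S^c}|^2\,.
\end{equation}
\end{lem}

\begin{proof}
A polynomial is called stable if it has no zero with all variables in the open upper half-plane. By Hurwitz's theorem, giving real values to some of its variables leaves it stable or identically zero. The same holds for a derivative $\partial Q$ along a vector with non-negative components. Indeed, factoring $Q$ in one variable at a time shows $\Im(\partial Q/Q)\le0$. By the open mapping theorem, $\partial Q/Q$ then vanishes either everywhere or nowhere.

Let $X=\operatorname{diag}(x_i)$, $Y=\operatorname{diag}(y_i)$. By the Cauchy--Binet formula,
\[
Q_0(x,y):=\det(AXA^*+Y)=\sum_{|S|+|T|=n}|\det A[S^c,T]|^2\prod_{i\in T}x_i\prod_{i\in S}y_i\,.
\]
This polynomial is stable, because $AXA^*+Y$ has positive definite imaginary part when all $\Im x_i,\Im y_i>0$. Define recursively
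\[
Q_i:=(\partial_{x_i}+r\partial_{y_i})Q_{i-1}\big|_{x_i=y_i=0}\,,\qquad(i=1,\dots,n)\,.
\]
Only the terms with $T=S^c$ survive all $n$ steps. So $Q_n$ is the sum in \eqref{eq:cap}, and $Q_n\ge r^n>0$. Each $Q_i$ is therefore stable. It is also affine in each variable and has non-negative coefficients.

Fix positive values of $x_j,y_j$ for $j>i$. Then
\[
Q_{i-1}=\alpha x_i+\beta y_i+b+c\,x_iy_i\,,\qquad Q_i=\alpha+r\beta\,,
\]
with $\alpha,\beta,b,c\ge0$, and $Q_{i-1}$ is stable in $(x_i,y_i)$. This forces $bc\le\alpha\beta$. Otherwise the zero $y_i=-(b+\alpha x_i)/(\beta+cx_i)$ would have imaginary part $(bc-\alpha\beta)\Im x_i/|\beta+cx_i|^2>0$ for $\Im x_i>0$. Hence
\[
\inf_{\xi>0}\frac{Q_{i-1}|_{x_i=\xi,\,y_i=r^2\xi}}{\xi}=\alpha+r^2\beta+2r\sqrt{bc}\le\alpha+r^2\beta+r(\alpha+\beta)=(1+r)Q_i\,.
\]
Let $\kappa_i$ be the infimum of $Q_i(x,r^2x)/\prod_{j>i}x_j$ over positive $x_j$, $j>i$. We have shown $\kappa_{i-1}\le(1+r)\kappa_i$, and so $\kappa_0\le(1+r)^nQ_n$. The substitution $x_i=e^{2u_i}$ gives $\kappa_0=e^{2\varphi_r}$.
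\end{proof}

Only principal minors occur in \eqref{eq:cap}, and these are the minors which a random potential controls.

\begin{prop}\label{prop:wegner}
Let $A=H_\Lambda$ and $0<r\le1$. Under Assumption~\ref{a:reg} alone,
\begin{equation}\label{eq:expmom}
\E\exp\big(s(\varphi_r-\log|\det H_\Lambda|)\big)\le\exp\big((K+1)r^{s/2}n\big)\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:wegner}
\E\big(\varphi_r-\log|\det H_\Lambda|\big)\le\frac{K+1}s\,r^{s/2}n\,,\qquad\E\log|\det H_\Lambda|\ge-\frac ns\log K\,.
\end{equation}
\end{prop}

\begin{proof}
For $x\in D\subset\Lambda$ the Schur complement formula gives
\[
\det A_D=(V(x)-w)\det A_{D\setminus\{x\}}\,,
\]
with $w$ not depending on $V(x)$, provided the last determinant is non-zero. By induction, all principal minors are almost surely non-zero.

Let $S=\{x_1,\dots,x_k\}$. Removing these sites in turn, we get $\det A/\det A_{S^c}=\prod_l(V(x_l)-w_l)$, where $w_l$ does not depend on $V(x_1),\dots,V(x_l)$. We apply Assumption~\ref{a:reg} to $V(x_1)$, then to $V(x_2)$, and so on. The result is
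\begin{equation}\label{eq:minors}
\E\,|\det A_{S^c}/\det A|^s\le K^{|S|}\,.
\end{equation}
Divide \eqref{eq:cap} by $|\det A|^2$ and take the power $s/2$, which is subadditive. By \eqref{eq:minors} the expectation is at most $(1+r)^{ns/2}(1+Kr^{s/2})^n$, which proves \eqref{eq:expmom}. Jensen's inequality, applied to \eqref{eq:expmom} and to \eqref{eq:minors} with $S=\Lambda$, gives \eqref{eq:wegner}.
\end{proof}

It remains to bound $\varphi_r$ from below. To this end we localize $\Phi_r$. Let $A$ be $H$ or $H_\Lambda$, let $D$ be a finite set of sites, and let $G_D(u)$ be the Gram matrix of the rows of $A^u$ labeled by $D$. We set
\[
\lambda:=\log(1/r)\,,\qquad\Theta_D(u):=\tfrac12\log\det\big(1+r^{-2}G_D(u)\big)\,,
\]
so that $\Theta_\Lambda=\Phi_r+n\lambda$ for $A=H_\Lambda$. With $u(S):=\sum_{x\in S}u(x)$, the Cauchy--Binet formula reads
\begin{equation}\label{eq:CB}
e^{2\Theta_D(u)}=\sum_{E\subset D}\ \sum_{|S|=|E|}|\det A[E,S]|^2\,e^{2\lambda|E|+2u(S)-2u(E)}\,.
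\end{equation}
Thus $\Theta_D$ is non-negative, increasing in $D$, and jointly convex in $(u,\lambda)$. In particular $\varphi_r$ is convex in $\log r$. By Fischer's inequality $\Theta_D$ is subadditive in $D$, and it is additive over groups of rows with disjoint supports. Finally, if two matrices differ only in their potentials $V,V'$, then
\begin{equation}\label{eq:lip}
|\Phi_r(u)-\Phi'_r(u)|\le\frac1{2r}\sum_x|V(x)-V'(x)|
\end{equation}
for all $u$. In fact their difference is gauge invariant, its trace norm bounds the $\ell^1$-distance between the singular values (Mirsky's inequality), and $\frac12\log(\sigma^2+r^2)$ has slope at most $1/(2r)$.

The next two lemmas are proven in the Appendix. They use the polytope $P:=\operatorname{conv}(\A\cup\{0\})$ and the cubes
\[
B:=\{0,\dots,\ell-1\}^d\,,\qquad B^+:=\{-\rho,\dots,\ell-1+\rho\}^d\,.
\]

\begin{lem}\label{lem:bulk}
Let Assumption~\ref{a:erg} hold, and let $g\in\R^d$, $r>0$.
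\begin{enumerate}
\item[(i)] For $A=(H^g)_\Lambda$ we have $(2n)^{-1}\log\det(AA^*+r^2)\to R_r(g)$ in $L^1(\Pp)$. This remains true for the rectangular matrix obtained by retaining some of the hopping terms that leave $\Lambda$.
\item[(ii)] $R$ is convex and $R(g)\le C+\max_{a\in P}a\cdot g$. Under Assumption~\ref{a:reg} it is bounded below.
\item[(iii)] Let $w$ be a function on $B^+$ with $|w|\le b$, possibly random and correlated with $H$. Then, with $C$ depending only on $d$ and $\rho$,
\[
\ell^{-d}\,\E\,\Theta_B(g+w)\ge R(g)+\lambda-Cb/\ell\,.
\]
\end{enumerate}
\end{lem}

We shall look at the sample from a random site $X$, chosen independently of $H$ with probability proportional to
\[
\chi(x):=\min\{1,(\delta(x)/m-1)_+\}\,,\qquad m:=L^{2/3}\,.
\]
The average over $X$ is denoted by $\langle\cdot\rangle$, and $\bar u(y):=\langle u(X+y)\rangle$.

\begin{lem}\label{lem:min}
Let Assumptions \ref{a:erg} and \ref{a:conn} hold, let $r\le1/(2M)$, and let $L$ be large. Let $u$ be a gauge on $\Lambda$ with $\Phi_r(u)\le\varphi_r+1$. Then there is $g\in\R^J$ such that, for $|y|\le m/2$ and $\ell+2\rho\le m/2$,
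\begin{gather}
\langle|\nabla u(X+y)|\rangle\le C\lambda\,,\label{eq:grad}\\
|\bar u(y)-\bar u(0)-g\cdot y|\le C\lambda|y|^2/m\,,\label{eq:affine}\\
\frac{\varphi_r+1}n+\lambda\ge\Big(1-\frac C\ell-\frac{Cm}L\Big)\,\ell^{-d}\langle\Theta_{X+B}(u)\rangle\,.\label{eq:tile}
\end{gather}
Neither $C$ nor the threshold for $L$ depends on $r$, $\ell$, $u$ or the realization of $H$.
\end{lem}

\section{The translation invariant case}\label{sec:clean}

For constant coefficients the gauge can be averaged over translations, after which it is nearly linear.

\begin{proof}[Proof of Theorem~\ref{thm:clean}]
The hypothesis on $\A$ implies that $0$ is interior to $P$, so all vertices of $P$ lie in $\A$. The Mahler measure of a Laurent polynomial is at least the modulus of the coefficient at any vertex of its Newton polytope. Hence $R(g)\ge\max_{a\in P}a\cdot g-\log M\ge-\log M$, and $U_J$ is finite.

Let $\varphi^0_r$ refer to the matrix without noise. We first claim that
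\begin{equation}\label{eq:cleanlow}
\varphi_r^0/n\ge U_J-o(1)\qquad\text{if }r\le1/(2M)\text{ and }\lambda=o(L^{1/3})\,.
\end{equation}
Take $u$ and $g$ as in Lemma~\ref{lem:min}, and $\ell=\lceil L^{1/3}\rceil$. Translation invariance and convexity give $\langle\Theta_{X+B}(u)\rangle\ge\Theta_B(\bar u)$. Adding a constant to a gauge has no effect. So \eqref{eq:affine} and Lemma~\ref{lem:bulk}(iii) yield
\[
\ell^{-d}\Theta_B(\bar u)\ge R(g)+\lambda-C\lambda\ell/m\ge U_J+\lambda-C\lambda\ell/m\,.
\]
We insert this in \eqref{eq:tile}. The errors $\lambda\ell/m$, $\lambda/\ell$ and $\lambda m/L$ are all $O(\lambda L^{-1/3})$, which proves \eqref{eq:cleanlow}.

Now let $\varphi_r$ refer to the matrix with noise, and consider the three scales
\[
r_0=\eta^{5/4}\,,\qquad r_1=\eta^{3/4}\,,\qquad r_2=\eta^{1/4}\,.
\]
The following estimates are uniform in $V$. By \eqref{eq:lip} and \eqref{eq:cleanlow} we have $\varphi_{r_1}/n\ge U_J-o(1)$. For fixed $r>0$ and $g\in\R^J$ we eventually have $\varphi_{r_2}\le\Phi_r(g)$, and $\Phi_r(g)/n\to R_r(g)$ by \eqref{eq:lip} and Lemma~\ref{lem:bulk}(i). Thus $\varphi_{r_2}/n\le U_J+o(1)$. Convexity and monotonicity in $\log r$ give
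\[
2\varphi_{r_1}-\varphi_{r_2}\le\varphi_{r_0}\le\varphi_{r_2}\,,
\]
whence $\varphi_{r_0}/n\to U_J$.

The matrix $\eta^{-1}H_\Lambda$ obeys Assumption~\ref{a:reg} with the constants of $V$. Applying \eqref{eq:wegner} to it with $r=\eta^{1/4}$, we find
\[
\E\big|\varphi_{r_0}-\log|\det H_\Lambda|\big|\le C\eta^{s/8}n\,.
\]
This proves \eqref{eq:main}. The convergence of $\mu_\Lambda$ follows as in Section~\ref{sec:esd}.
\end{proof}

\section{Proof of the variational formula}\label{sec:proof}

With disorder the best gauge depends on the realization and cannot be averaged. We pass instead to a stationary limit, to which the following lemma applies.

\begin{lem}\label{lem:stat}
Let $u$ be a random gauge on $\Z^d$ with $u(0)=0$. Suppose that $(H,\nabla u)$ is jointly stationary and ergodic, that $H$ has law $\Pp$, and that $\nabla u(0)$ is integrable with mean $g$. Then, for every $r>0$,
\[
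\liminf_{\ell\to\infty}\ell^{-d}\,\E\,\Theta_B(u)\ge R(g)+\lambda\,.
\]
\end{lem}

\begin{proof}
Let $w(x):=u(x)-g\cdot x$, and let $w_k(x)$ be the average of $w$ over $x+\{0,\dots,k-1\}^d$. Then $\E|w(x)-w_k(x)|\le Ck$ for all $x$. By the mean ergodic theorem, $\varepsilon_k:=\E|\nabla w_k(0)|\to0$. Hence $\E|w(x)|\le2Ck+d\varepsilon_k|x|$ for every $k$, and so
\begin{equation}\label{eq:sublinear}
\max_{x\in B^+}\E|w(x)|=o(\ell)\,.
\end{equation}

Fix $\varepsilon>0$ and truncate $w$ by setting $\tilde w:=\max\{-\varepsilon\ell,\min\{w,\varepsilon\ell\}\}$. Let $D$ consist of those $x\in B$ for which $\tilde w=w$ at all sites within distance $\rho$ of $x$. By \eqref{eq:sublinear} the probability of $x\notin D$ tends to zero, uniformly in $x\in B$. Monotonicity and subadditivity give
\[
\Theta_B(u)\ge\Theta_D(u)=\Theta_D(g+\tilde w)\ge\Theta_B(g+\tilde w)-\sum_{x\in B\setminus D}\Theta_{\{x\}}(g+\tilde w)\,.
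\]
Truncation does not increase differences, so that
\[
\Theta_{\{x\}}(g+\tilde w)\le C_{r,g}+\sum_{a\in\A}|\nabla_aw(x)|\,.
\]
These bounds are integrable, and their distribution depends on neither $x$ nor $\ell$. The sum over $B\setminus D$ thus has expectation $o(\ell^d)$. By Lemma~\ref{lem:bulk}(iii) the remaining term has expectation at least $\ell^d(R(g)+\lambda-C\varepsilon)$. Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $Z_L:=n^{-1}\log|\det H_\Lambda|-U_J$. Every $g\in\R^J$ defines a gauge on $\Lambda$, whence $\log|\det H_\Lambda|\le\Phi_r(g)$. By Lemma~\ref{lem:bulk}(i), and since $r$ and $g$ are arbitrary, $\E(Z_L)_+\to0$. Eq.~\eqref{eq:main} will follow once we know $\liminf\E Z_L\ge0$. By \eqref{eq:wegner} it suffices to prove
\begin{equation}\label{eq:goal}
\liminf_{L\to\infty}n^{-1}\E\varphi_r\ge U_J
\end{equation}
for each fixed $r\le1/(2M)$.

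\emph{A supporting plane.} By Lemma~\ref{lem:bulk}(ii), the function $h\mapsto\inf_{g\in\R^J}R(h+g)$ is finite and convex on $\R^I$. Let $j\in\R^I$ be a subgradient at $h=0$, so that
\begin{equation}\label{eq:support}
R(g)\ge U_J+j\cdot g\,,\qquad(g\in\R^d)\,.
\end{equation}
The upper bound on $R$ forces $j\in P$. We write $j=\sum_ap_aa$ as a convex combination of the vertices of $P$ and claim that
\begin{equation}\label{eq:Y}
Y_B(u):=\Theta_B(u)-\sum_{x\in B}\sum_ap_a\nabla_au(x)\ge0
\end{equation}
for every gauge. It is enough to show $\Theta_B(u)\ge\sum_{x\in B}\nabla_au(x)$ for each vertex $a$. For $a=0$ this is clear. Otherwise choose $\theta\in\R^d$ with $\theta\cdot a>\theta\cdot a'$ for all other $a'\in\A\cup\{0\}$. The entry $H(x,y+a)$ vanishes unless $y=x$ or $\theta\cdot y<\theta\cdot x$. So $H[B,B+a]$ is triangular, and its determinant has modulus $\prod_{x\in B}|t_a(x)|\ge r^{|B|}$. The term $E=B$, $S=B+a$ of \eqref{eq:CB} proves the claim.

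\emph{A stationary limit.} For each realization let $u$ be the first gauge, in an enumeration of the rational-valued ones, with $\Phi_r(u)\le\varphi_r+1$. This choice is measurable. Consider the random field on $\Z^d$ whose value at $y$ consists of the coefficients of $H_\Lambda$ at $X+y$ and of $\nabla u(X+y)$. For $|y|>m/2$ we give it some fixed value. By \eqref{eq:grad} the laws of these fields are tight in the product topology. We pass to a subsequence along which the lower limit in \eqref{eq:goal} is attained and the laws converge to some $\mathbb Q$.

The limit $\mathbb Q$ is stationary, since the laws of $X$ and $X+e_i$ differ by $O(1/m)$ in total variation. Under $\mathbb Q$ the coefficients have law $\Pp$. Indeed, $X$ is independent of $H$, and a fixed neighborhood of $X$ meets one of the seams $x_i=L_i$ with vanishing probability. The second component of the field is integrable by \eqref{eq:grad} and Fatou's lemma. It is the gradient of a gauge $u$ on $\Z^d$ with $u(0)=0$, because being curl-free is a closed condition.

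Since $j$ is orthogonal to $\R^J$, \eqref{eq:affine} shows that
\[
\Big\langle\sum_{x\in X+B}\sum_ap_a\nabla_au(x)\Big\rangle=\sum_{y\in B}\sum_ap_a\nabla_a\bar u(y)=O(1/m)
\]
for fixed $\ell$. Thus $\Theta$ may be replaced by $Y$ in \eqref{eq:tile} as $L\to\infty$. By \eqref{eq:Y}, $Y_B$ is a non-negative continuous function of finitely many values of the field. Its expectation is therefore lower semicontinuous under weak convergence. For $\ell>C$ we obtain
\begin{equation}\label{eq:lsc}
\liminf_{L\to\infty}n^{-1}\E\varphi_r+\lambda\ge(1-C/\ell)\,\ell^{-d}\,\E_{\mathbb Q}Y_B\,.
\end{equation}

\emph{Ergodic components.} Since $\Pp$ is ergodic, almost every ergodic component $\mathbb Q'$ of $\mathbb Q$ has marginal $\Pp$. It also has an integrable gradient, say with mean $g$. By Lemma~\ref{lem:stat} and \eqref{eq:support},
\[
\liminf_{\ell\to\infty}\ell^{-d}\,\E_{\mathbb Q'}Y_B\ge R(g)+\lambda-j\cdot g\ge U_J+\lambda\,.
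\]
As $Y_B\ge0$, Fatou's lemma gives the same bound for $\mathbb Q$. Letting $\ell\to\infty$ in \eqref{eq:lsc} proves \eqref{eq:goal}, and hence \eqref{eq:main}. For the convergence of $\mu_\Lambda$ see Section~\ref{sec:esd}.
\end{proof}

\begin{rem}
For constant hopping and i.i.d.\ potential, as in the Hatano--Nelson model, \eqref{eq:main} also holds almost surely along $L=1,2,\dots$. In fact, by \eqref{eq:lip} and McDiarmid's inequality, $\varphi_r$ deviates from its mean by $\varepsilon n$ with probability exponentially small in $n$. For small $r$, \eqref{eq:expmom} gives a bound of the same kind for the event $\varphi_r-\log|\det H_\Lambda|>\varepsilon n$. Since $n\ge L$, the Borel--Cantelli lemma applies.
\end{rem}

We can now count the Lyapunov exponents. This is done by closing a piece of the strip in two different ways.

\begin{proof}[Proof of Theorem~\ref{thm:lyap}]
Let $k>2\rho$, $\Lambda=(\Z/k\Z)\times\Gamma$ and $n=kN$. For a unitary matrix $W$ of order $(q+1)N$, consider the square matrix
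\[
\mathcal M_W:(\psi_{1-q},\dots,\psi_{k+1})\mapsto\big(\Psi_1-W\Psi_{k+1},(H\psi)_1,\dots,(H\psi)_k\big)\,.
\]
The change to the variables $\Psi_1,(H\psi)_1,\dots,(H\psi)_k$ is triangular. In these variables $\Psi_{k+1}$ is $T(k)\Psi_1$ plus a linear function of the $(H\psi)_j$. Therefore
\begin{equation}\label{eq:MW}
|\det\mathcal M_W|=|\det(1-WT(k))|\prod_{x\in\Lambda}|t_{e_1}(x)|\,.
\end{equation}
We use this to estimate
\[
\mathcal F_{k,\Gamma}(H):=\E\log|t_{e_1}(0)|+\frac1n\,\E\sum_i\log(1+\sigma_i(k))\,.
\]

First take $W=1$. The change to the variables $\Psi_1-\Psi_{k+1},\psi_2,\dots,\psi_{k+1}$ is unimodular and shows $|\det\mathcal M_1|=|\det H_\Lambda|$. Since $|\det(1-T(k))|\le\prod_i(1+\sigma_i(k))$, we get
\[
\mathcal F_{k,\Gamma}(H)\ge n^{-1}\E\log|\det H_\Lambda|\,.
\]
Next choose $W$ by polar decomposition so that $WT(k)=-|T(k)|$. Then the first factor in \eqref{eq:MW} equals $\prod_i(1+\sigma_i(k))$. The first $(q+1)N$ rows of $\mathcal M_W$ form a matrix of norm at most $2$. If $A$ is the matrix of the other rows, Fischer's inequality gives
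\[
|\det\mathcal M_W|\le2^{(q+1)N}\det(AA^*+r^2)^{1/2}
\]
for every $r>0$. We apply Theorem~\ref{thm:main} to the first bound. To the second we apply Lemma~\ref{lem:bulk}(i), with direction $1$ open, and then let $r\downarrow0$. The outcome is
\begin{equation}\label{eq:sandwich}
U_J\le\liminf_{k,L\to\infty}\mathcal F_{k,\Gamma}(H)\le\limsup_{k,L\to\infty}\mathcal F_{k,\Gamma}(H)\le R(0)\,.
\end{equation}

Any $H^g$ obeys the same assumptions as $H$ and has the Ronkin function $R(g+\cdot)$. The transfer matrix of $H^{he_1}$ is $e^{-kh}T(k)$, up to conjugation by a diagonal matrix of condition number $e^{q|h|}$. Thus
\[
\mathcal F_{k,\Gamma}(H^{he_1})=F_{k,\Gamma}(h)+h+\E\log|t_{e_1}(0)|+O(1/k)
\]
uniformly in $\Gamma$. Eq.~\eqref{eq:sandwich} for $H^{he_1}$ now proves the last statement of the theorem. It also gives the lower bound in \eqref{eq:lyap}, because $F_{k,\Gamma}(h)\to N^{-1}\sum_i(\gamma_i-h)_+$ as $k\to\infty$ by bounded convergence.

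A further gauge $g\in\R^J$ leaves $t_{e_1}$ unchanged and conjugates $T(k)$ by a matrix independent of $k$. So it does not affect $\lim_{k\to\infty}\mathcal F_{k,\Gamma}$. The upper bound in \eqref{eq:lyap} follows by applying \eqref{eq:sandwich} to $H^{he_1+g}$ and minimizing over $g$.

Finally, $N^{-1}\sum_i(\gamma_i-h)_+$ is convex in $h$, with right derivative $-N^{-1}\#\{i\mid\gamma_i>h\}$. One-sided derivatives of convergent convex functions converge wherever the limit is differentiable. This is \eqref{eq:count}.
\end{proof}

\section{Appendix}

\subsection{Proofs of the lemmas on gauges}

\begin{proof}[Proof of Lemma~\ref{lem:bulk}]
(i) The matrices $AA^*$ are uniformly bounded. By the Weierstrass theorem we may thus replace $\log(\,\cdot+r^2)$ by a polynomial $p$. The diagonal entries of $p(AA^*)$ agree with those of $p(H^g(H^g)^*)$, except within a fixed distance of the boundary or of a seam. That concerns $o(n)$ sites. The representatives of the samples form a F{\o}lner sequence, and the mean ergodic theorem concludes the proof.

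(ii) On an open cube every $g\in\R^d$ is a gauge, and $\E\Phi_r(g)/n\to R_r(g)$ by (i). So $R_r$ is convex, and so is its decreasing limit $R$. The lower bound follows from $\Phi_r(g)\ge\log|\det H_\Lambda|$ and \eqref{eq:wegner}. The upper bound follows from $R(g)\le\log\|H^g\|$.

(iii) We keep only the terms $E=B$ of \eqref{eq:CB}. The sets $S$ that contribute lie in $B^+$, whence $|B\setminus S|=|S\setminus B|\le|B^+\setminus B|$. So $|w(S)-w(B)|\le C\ell^{d-1}b$, and
\[
\Theta_B(g+w)\ge\tfrac12\log\det G_B(g)+\ell^d\lambda-C\ell^{d-1}b\,.
\]
For $\varepsilon>0$, the matrix $G_B(g)+\varepsilon^2$ is the compression to $B$ of the operator $O=H^g(H^g)^*+\varepsilon^2$. Jensen's inequality gives $\log\langle v,Ov\rangle\ge\langle v,(\log O)v\rangle$ for unit vectors $v$. Summing over an eigenbasis of $G_B(g)$ and using stationarity, we find
\[
\tfrac12\,\E\log\det(G_B(g)+\varepsilon^2)\ge\ell^dR_\varepsilon(g)\,.
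\]
The claim follows by monotone convergence as $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:min}]
The weight $\chi$, extended by zero outside $\Lambda$, has Lipschitz constant $1/m$. It is constant along the periodic directions and vanishes where $\delta\le m$. Its sum $Z$ is at least $n(1-2m/L)$.

Let $\ell'=\ell+2\rho$. Consider the grid of points whose open coordinates are multiples of $\ell'$ and whose periodic coordinates $x_i$ are among the first $\lfloor L_i/\ell'\rfloor$ multiples of $\ell'$. The cubes $x+B^+$ based at these points are disjoint. By monotonicity and additivity, $\Theta_\Lambda$ dominates the sum of $\Theta_{x+B}$ over the grid points with $x+B^+\subset\Lambda$. Averaging over all translates of the grid gives
\begin{equation}\label{eq:pack}
\Theta_\Lambda(u)\ge(\ell')^{-d}(1-\ell'/L)^d\sum_{x:\ x+B^+\subset\Lambda}\Theta_{x+B}(u)\,.
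\end{equation}
The sum is at least $Z\langle\Theta_{X+B}(u)\rangle$, which proves \eqref{eq:tile}.

By the choice of $u$ we have $\Theta_\Lambda(u)\le\Theta_\Lambda(0)+1\le Cn\lambda$. If $\delta(x)>\rho$ and $a\in\A$, then $\Theta_{\{x\}}(u)\ge(\nabla_au(x))_+$, because $|t_a(x)|\ge r$. So \eqref{eq:pack} with $\ell=1$ yields
\begin{equation}\label{eq:pos}
\sum_{\delta(x)>\rho}(\nabla_au(x))_+\le Cn\lambda\,.
\end{equation}
For $a\in\A\cap\R^I$ the set $\{\delta>\rho\}$ is invariant under translation by $a$, and $\nabla_au$ sums to zero on it. Hence \eqref{eq:pos} holds for $-a$ as well. By Assumption~\ref{a:conn}, each $\pm e_i$ is a sum of vectors obeying \eqref{eq:pos}. Telescoping along these finitely many paths gives, for large $L$,
\begin{equation}\label{eq:BV}
\sum_{\delta(x)>m/2}|\nabla u(x)|\le Cn\lambda\,.
\end{equation}
This implies \eqref{eq:grad}.

Finally, set $g:=\nabla\bar u(0)$. Then $g\in\R^J$, since $\bar u$ is constant along the periodic directions. For $|y|\le m/2$, \eqref{eq:BV} gives
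\[
|\nabla\bar u(y)-g|=Z^{-1}\Big|\sum_x(\chi(x-y)-\chi(x))\nabla u(x)\Big|\le C\lambda|y|/m\,.
\]
Summation along a shortest lattice path from $0$ to $y$ proves \eqref{eq:affine}.
\end{proof}

\subsection{From determinants to eigenvalues}\label{sec:esd}

The argument is standard and applies to both Theorems \ref{thm:main} and \ref{thm:clean}. We restore $z$ and set
\[
U_\Lambda(z):=\frac1n\log|\det(H_\Lambda-z)|=\int\log|z-\zeta|\,\dif\mu_\Lambda(\zeta)\,.
\]
All $\mu_\Lambda$ are supported in one disc. By Minkowski's inequality the $U_\Lambda$ are then bounded in $L^2(D)$ for every disc $D$, uniformly in the sample and the realization. Together with \eqref{eq:main} this gives $U_\Lambda\to U_J$ in $L^1(\Pp\times\dif^2z|_D)$.

Every subsequence thus has a further subsequence along which $U_\Lambda\to U_J$ in $L^1_{\mathrm{loc}}$ almost surely. Along it, $\mu_\Lambda=(2\pi)^{-1}\Delta U_\Lambda$ converges to $\mu_J$ as a distribution. Since the supports are bounded, $\mu_J$ is a probability measure and the convergence is weak. This proves convergence in probability.

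\begin{proof}[Proof of Corollary~\ref{cor:skin}]
Weak convergence with bounded supports implies convergence of the logarithmic potentials as distributions. So $U_J$ agrees almost everywhere with the logarithmic potential of $\mu_J$. The same is true for $J=\emptyset$, where Assumption~\ref{a:conn} holds all the more. Hence $\mu_J=\mu_\emptyset$ if and only if $U_J(z)=R(z,0)$ for almost every $z$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AM} Aizenman, M., Molchanov, S.: Localization at large disorder and at extreme energies: an elementary derivation. Commun. Math. Phys. \textbf{157}, 245--278 (1993)
\bibitem{AO} Anari, N., Oveis Gharan, S.: A generalization of permanent inequalities and applications in counting and optimization. Proc. 49th ACM STOC, 384--396 (2017)
\bibitem{BPZ} Basak, A., Paquette, E., Zeitouni, O.: Spectrum of random perturbations of Toeplitz matrices with finite symbols. Trans. Amer. Math. Soc. \textbf{373}, 4999--5023 (2020)
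\bibitem{Br} Brown, L. G.: Lidskii's theorem in the type II case. Geometric Methods in Operator Algebras (Kyoto, 1983), 1--35 (1986)
\bibitem{CH} Claes, J., Hughes, T. L.: Skin effect and winding number in disordered non-Hermitian systems. Phys. Rev. B \textbf{103}, L140201 (2021)
\bibitem{CKP} Cohn, H., Kenyon, R., Propp, J.: A variational principle for domino tilings. J. Amer. Math. Soc. \textbf{14}, 297--346 (2001)
\bibitem{CS} Craig, W., Simon, B.: Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices. Commun. Math. Phys. \textbf{90}, 207--218 (1983)
\bibitem{DM} Dal Maso, G., Modica, L.: Nonlinear stochastic homogenization and ergodic theory. J. Reine Angew. Math. \textbf{368}, 28--42 (1986)
\bibitem{De} Deninger, C.: Determinants on von Neumann algebras, Mahler measures and Ljapunov exponents. J. Reine Angew. Math. \textbf{651}, 165--185 (2011)
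\bibitem{EW} Eckmann, J.-P., Wayne, C. E.: Liapunov spectra for infinite chains of nonlinear oscillators. J. Stat. Phys. \textbf{50}, 853--878 (1988)
\bibitem{GK1} Goldsheid, I. Ya., Khoruzhenko, B. A.: Distribution of eigenvalues in non-Hermitian Anderson models. Phys. Rev. Lett. \textbf{80}, 2897--2900 (1998)
\bibitem{GK2} Goldsheid, I. Ya., Khoruzhenko, B. A.: The Thouless formula for random non-Hermitian Jacobi matrices. Israel J. Math. \textbf{148}, 331--346 (2005)
\bibitem{Gr} Grabsch, A.: Exact Lyapunov spectrum and localization length of the multichannel disordered Schr\"odinger equation. arXiv:2611.34455 (2026)
\bibitem{GS} Graf, G. M., Shapiro, J.: The bulk-edge correspondence for disordered chiral chains. Commun. Math. Phys. \textbf{363}, 829--846 (2018)
\bibitem{Gu} Gurvits, L.: Van der Waerden/Schrijver--Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all. Electron. J. Combin. \textbf{15}, R66 (2008)
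\bibitem{HN} Hatano, N., Nelson, D. R.: Localization transitions in non-Hermitian quantum mechanics. Phys. Rev. Lett. \textbf{77}, 570--573 (1996)
\bibitem{Hi} Hirschman, I. I.: The spectra of certain Toeplitz matrices. Illinois J. Math. \textbf{11}, 145--159 (1967)
\bibitem{KOS} Kenyon, R., Okounkov, A., Sheffield, S.: Dimers and amoebae. Ann. of Math. \textbf{163}, 1019--1056 (2006)
\bibitem{Mo} Molinari, L. G.: Non-Hermitian spectra and Anderson localization. J. Phys. A \textbf{42}, 265204 (2009)
\bibitem{Ne} Newman, C. M.: The distribution of Lyapunov exponents: exact results for random matrices. Commun. Math. Phys. \textbf{103}, 121--126 (1986)
\bibitem{OKSS} Okuma, N., Kawabata, K., Shiozaki, K., Sato, M.: Topological origin of non-Hermitian skin effects. Phys. Rev. Lett. \textbf{124}, 086801 (2020)
\bibitem{Ru} Ruelle, D.: Large volume limit of the distribution of characteristic exponents in turbulence. Commun. Math. Phys. \textbf{87}, 287--302 (1982)
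\bibitem{SS} Schmidt, P., Spitzer, F.: The Toeplitz matrices of an arbitrary Laurent polynomial. Math. Scand. \textbf{8}, 15--38 (1960)
\bibitem{Si} Sinai, Ya. G.: A remark concerning the thermodynamical limit of the Lyapunov spectrum. Int. J. Bifurcation Chaos \textbf{6}, 1137--1142 (1996)
\bibitem{Sn} \'Sniady, P.: Random regularization of Brown spectral measure. J. Funct. Anal. \textbf{193}, 291--313 (2002)
\bibitem{SV} Straszak, D., Vishnoi, N. K.: Real stable polynomials and matroids: optimization and counting. Proc. 49th ACM STOC, 370--383 (2017)
\bibitem{WSW} Wang, H.-Y., Song, F., Wang, Z.: Amoeba formulation of non-Bloch band theory in arbitrary dimensions. Phys. Rev. X \textbf{14}, 021011 (2024)
\end{thebibliography}

\end{document}
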